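# Stabilization in a fixed link type: a uniform bound for transversal links, Legendrian links and closed braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** How far from transversally simple can a knot type be? We prove that each link type has a number $N$ such that any two of its transversal representatives with the same Bennequin invariants become transversally isotopic after $N$ stabilizations of each component. The same holds for Legendrian links. It follows that every closed braid and every grid diagram, however large, simplifies monotonically to a minimal one after a number of stabilizations that depends only on its link type.

## 1 Introduction and description of results

The subject of this paper is the number of stabilizations needed to pass between two representatives of one link type. Links lie in $S^3$ with its standard tight contact structure. They are oriented, and their components are numbered.

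A link is *transversal* if it is positively transverse to the contact planes, and *Legendrian* if it is tangent to them. Its *classical invariants* are, in the first case, the Bennequin invariants $\beta$ of its components. In the second case they are the Thurston–Bennequin and rotation numbers $\mathrm{tb}$, $\mathrm{rot}$ of its components. A transversal stabilization lowers $\beta$ by 2. A positive or negative Legendrian stabilization lowers $\mathrm{tb}$ by 1 and changes $\mathrm{rot}$ by $\pm1$. Stabilizations are well defined on isotopy classes and commute. We write $S^N(L)$ for the result of stabilizing every component of a Legendrian link $L$ positively $N$ times and negatively $N$ times.

Birman and Menasco [BM3] showed that the knot type and $\beta$ do not determine a transversal knot. Fuchs and Tabachnikov [FT] had proved that two representatives with the same classical invariants become isotopic after enough stabilizations, but the number they use depends on the pair. No number serves for all knot types at once [ELT].

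Within one knot type there are two general finiteness theorems. Colin, Giroux and Honda [CGH2] showed that only finitely many Legendrian knots have a given $\mathrm{tb}$, and Etnyre [Et] showed that only finitely many transversal knots have a given $\beta$. Neither theorem limits the number of stabilizations as these invariants tend to $-\infty$. Such a limit can be read off where there is a complete classification, as for torus knots and twist knots [EH, ENV]. It would also follow from the conjecture, recorded in [DP2], that a link type has only finitely many non-destabilizable Legendrian representatives. We neither use nor prove that conjecture.

Our main result, Theorem 1, is that the limit always exists. *For every link type there is an $N$ such that $S^N(L)$ is determined by the classical invariants of $L$, for all Legendrian representatives $L$. The corresponding statement holds for transversal representatives.*

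This has consequences in which contact structures do not appear. Closed braids and grid diagrams of the unknot can be simplified without any stabilization [BM1, Dy]. For other knots this fails. The *Markov Theorem Without Stabilization* [BM2] supplies additional moves, whose list grows with the braid index. For grid diagrams, the failure is governed by non-destabilizable Legendrian links [DP1, HK].

We prove in Theorems 2 and 3 that the moves which suffice for the unknot suffice for every link, once a bounded number of stabilizations has been made at the start. The bound does not depend on the braid index or grid size. Theorem 2 includes a transversal version with no hypothesis of minimal braid index. This is one answer to the fourth problem in [BM3], with boundedly many stabilizations taking the place of templates. Our proof is by compactness, and it gives no numerical value for $N$.

The paper is arranged as follows. Sections 2.1 and 2.2 collect tools. In Section 2.3 we adapt the normalization of Colin, Giroux and Honda [CGH1, CGH2] to a triangulation which contains the link. A sequence of increasingly complicated Legendrian links is then described by normal tori which the link crosses. Sections 2.4–2.6 contain the new argument, which uses the compressibility of these tori in $S^3$ to simplify the links at bounded cost. Section 3 gives the applications and some open problems.

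## 2 Legendrian links and Lutz modifications

This section is devoted to the proof of Theorem 1. Contact structures are positive and cooriented.

### 2.1 Tools from contact topology

We use the following known results.

**(F1)** Tight structures on a ball, or on $S^2\times I$, which agree near the boundary are isotopic relative to the boundary. Tight structures on $S^3$ and $\mathbb R^3$ are standard [El1, El2, Ge]. In $S^3$, the invariants $\mathrm{tb}$ and $\beta$ are bounded above in each knot type, and a Legendrian unknot has $\mathrm{tb}<0$ [Be, El1].

**(F2)** We use the basic theory of convex surfaces: genericity, Giroux's flexibility theorem and Legendrian realization [Gi, Ho1]. In a tight manifold, a convex disc with Legendrian boundary has no closed dividing curves. If it has several dividing arcs, an outermost one yields a bypass which destabilizes the boundary [Ho1, EH]. Two tight balls glued along a convex disc with Legendrian boundary and one dividing arc form a tight ball [Co, Ho2]. A solid torus with prescribed convex boundary carries finitely many tight structures up to isotopy relative to the boundary [Ho1].

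**(F3)** Two Legendrian tangles in a contact 3–manifold which are smoothly isotopic, relative to a neighborhood of the boundary, have a common stabilization. This is the theorem of [FT]; see [DG] for arbitrary manifolds. Its proof is local, and applies to arcs with fixed ends as well as to circles.

Call two Legendrian links *$C$–close* if they have a common stabilization which is obtained from each by at most $C$ stabilizations.

**Lemma 1.** *Let $\Omega$ be a compact tight contact manifold and $Y$ a ball in its interior. Let $h$ be a diffeomorphism of $\Omega$ which is contact near $Y$ and is isotopic to the identity relative to a neighborhood of $\partial\Omega$. Let $\Lambda\subset\Omega\setminus\operatorname{int}Y$ be a Legendrian tangle such that $h(\Lambda)$ is Legendrian. Then there is a $C$ with the following property. For every contact embedding $\Omega\subset S^3$, and every Legendrian link $L$ which meets $\Omega\setminus\operatorname{int}Y$ in $\Lambda$, the links $L$ and $h(L)$ are $C$–close.*

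*Proof.* By (F1), $Y$ has a neighborhood contactomorphic to standard $\mathbb R^3$ on which $h$ is contact. Dilation reduces smooth embeddings of $Y$ to frames in $\Omega$, and contact embeddings to contact frames. The isotopy from the identity to $h$ gives a path of frames with contact endpoints. Since $SO(3)/SO(2)$ is simply connected, this path is homotopic to a path of contact frames.

Hence there is a contact isotopy $g_t$, supported in the interior of $\Omega$, such that $g_1^{-1}h$ is the identity near $Y$ and is isotopic to the identity relative to $Y\cup\partial\Omega$. Apply (F3) to $\Lambda$ and $g_1^{-1}h(\Lambda)$. ∎

**Lemma 2.** *A tight solid torus with convex boundary and longitudinal dividing curves has a contact embedding into any neighborhood of any oriented Legendrian knot $\gamma$. The embedding can be chosen to take the oriented core to a curve isotopic to $\gamma$, and the framing by dividing curves to the contact framing of $\gamma$.*

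*Proof.* Attach an invariant collar to put the boundary in standard form. Let $\Gamma$ be the dividing set of a convex meridian disc $D$ whose boundary meets each dividing curve once. By flexibility and (F1), the structure is the $S^1$–invariant one on $D\times S^1$ determined by $\Gamma$.

The arcs of $\Gamma$ can be joined, in a larger disc, into a single arc. The invariant structure over the larger disc is a standard neighborhood of a Legendrian knot, and this embeds in any neighborhood of $\gamma$. ∎

### 2.2 Legendrian foliations, stacks and winding numbers

Suppose that an open set in a contact manifold is foliated by Legendrian arcs, the *leaves*. A surface is *horizontal* if it is transverse to the leaves, and *vertical* if it is a union of leaf segments.

Along a leaf, the contact plane projects to a monotonically turning line in the local leaf space. The structure is therefore modeled on $\cos\theta\,dx-\sin\theta\,dy=0$, with the $\theta$–lines as leaves. Moving each point along its leaf through one full turn is a contactomorphism $\sigma$. It is defined wherever a direction has been chosen and the leaves are long enough.

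Let $H$ be compact and horizontal. If the leaf segments from $H$ to $\sigma^m(H)$ are disjoint, we call their union $H\times[0,m]$ a *stack* of height $m$. Its contact structure depends only on $m$ and on the characteristic foliation of $H$.

The *Lutz modification* $\xi(F)$ of $\xi$ along a horizontal surface $F$ inserts one full turn in each leaf segment of a thin collar of $F$. Modifications which add the same turning to every leaf are related by an isotopy along the leaves, obtained by matching angles; see Section 3 of [CGH1]. In particular, modifying along $F$ and then along $F'$ is equivalent to modifying along the Haken sum $F+F'$.

A horizontal surface has a nonsingular characteristic foliation. For a cooriented simple closed curve $c$ on it, let the *winding number* $\omega(c)$ be the number of turns that $c$ makes relative to this foliation. We choose the sign so that, for a compact horizontal surface $H$ with boundary cooriented inward,

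$$\sum_{c\subset\partial H}\omega(c)=\chi(H).\tag{1}$$

The winding number changes sign with the coorientation. It is unchanged by isotopy in the surface and by sliding along the leaves.

A stack on an annular neighborhood of $c$ is the region between two graphs in

$$M_\omega=\big(\mathbb R/2\pi\mathbb Z\times\mathbb R\times\mathbb R,\ \ \cos(z+\omega x)\,dx-\sin(z+\omega x)\,dy\big),$$

where $\omega=\pm\omega(c)$ and $c$ lies in $\{y=0\}$. The contact planes are tangent to $\{y=0\}$ along the curves $z+\omega x\equiv\pi/2 \pmod \pi$, which we call *divides*. When $\omega=0$ the divides are closed. This gives:

**(W)** *If $\omega(c)=0$, a sufficiently tall stack on $c$ contains a Legendrian copy of $c$ whose contact framing is its surface framing. So, if that stack lies in a tight $S^3$, the curve $c$ is not an unknot with surface framing zero.*

When $\omega\neq0$, a stack of one fixed height can be stretched to embed in arbitrarily tall ones.

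**Lemma 3.** *Let $\omega\ne0$. There are $m>0$ and a positive multiple $s$ of $2\pi$ with the following property. For every $k\ge0$, some contactomorphism $\psi_k$ of $M_\omega$ is the identity for $z\le0$, translates $z$ by $ks$ for $z\ge m$, and maps $\{|y|\le1\}$ into $\{|y|\le2\}$.*

*Proof.* We use two contact vector fields. One is the screw motion $v=\partial_z-\omega^{-1}\partial_x$. The other is the lift $v'$ of $-y\partial_y$, whose $z$–component has absolute value at most $1/2$. Multiplying the Hamiltonian of either by a function $f(z)$ multiplies the field by $f$, up to an error which is $O(|f'|)$ on $\{|y|\le2\}$.

Let $\lambda$ be a multiple of $2\pi$. Cut off $v'$ by a function of slope $O(1/\lambda)$ which is supported in $[0,m]$ and equals 1 on $[\lambda-1,m-\lambda+1]$. For $\lambda$ large, independently of $m$, the time-one map $\psi'$ sends $\{|y|\le1\}$ into $\{|y|\le3/2\}$. The image meets $\{\lambda\le z\le m-\lambda\}$ only where $|y|<1/2$.

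Next choose a multiple $s\ge2\lambda$ of $2\pi|\omega|$. Cut off $v$ by a function of slope $O(1/m)$ which rises from 0 to 1 over $[\lambda,m-\lambda]$. For $m$ large, the time-$s$ map $\psi''$ changes $y$ by less than $1/2$ on $\{|y|\le 3/2\}$. It is the identity for $z\le\lambda$, and translation by $s$ for $z\ge m-\lambda$.

So $\psi_1=\psi''\psi'$ has the required properties. Moreover, $\psi_1(\{|y|\le1\})$ meets $\{\lambda\le z\le\lambda+m\}$ only where $|y|\le1$. We may therefore put $\psi_{k+1}=\tau\psi_k\tau^{-1}\psi_1$, where $\tau$ translates $z$ by $\lambda$. ∎

### 2.3 The construction of normal tori

Fix a smooth link $K$ of type $\mathcal X$, and a smooth triangulation of $S^3$ with $K$ in its 1–skeleton. Choose small balls about the vertices. By an *edge* we mean the part of a 1–simplex outside these balls. Let $G$ be the union of $K$ and the edges.

By Legendrian approximation we can fix a tight structure $\xi_{\rm ref}$ with the following properties.

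- $G$ is Legendrian.
- Three Legendrian arcs cut the corners off each face. They leave a convex hexagon, disjoint from the balls, with negative twisting along every side.
- Let $Z$ be the union of the balls and the corners. The components of $Z$ lie in disjoint Darboux balls, each of which meets $K$ in a Legendrian coordinate axis or not at all.

Consider a tight structure $\xi$ on $S^3$ which equals $\xi_{\rm ref}$ near $Z$ and makes $G$ Legendrian. Let $\ell_e(\xi)$ be the number of additional left-handed turns that $\xi$ makes along the edge $e$, compared with $\xi_{\rm ref}$. We call $\xi$ a *realization* if every $\ell_e(\xi)\ge0$, and we call the vector $\ell(\xi)$ its *length*. Vectors are ordered coordinatewise, so $u<u'$ means $u\le u'$ and $u\neq u'$.

A realization makes $K$ into a Legendrian link $L(\xi)$. The Thurston–Bennequin number of each component is a constant minus the sum of the lengths of its edges. We freely change realizations by isotopies which preserve $G$ and are fixed near $Z$.

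There is a constant $c_0$ such that, for every Legendrian link $L$ of type $\mathcal X$, the link $S^{c_0}(L)$ has the form $L(\xi)$. Indeed, by (F1) we may choose $c_0$ so that no component of $S^{c_0}(L)$ has larger $\mathrm{tb}$ than it has in $L(\xi_{\rm ref})$. Place small copies of the Darboux balls in position along this link and in its complement. Rotate them about the link to distribute the twisting among its edges. Finally, approximate the other edges by sufficiently stabilized Legendrian arcs.

A realization is *reduced* if no edge of positive length can be destabilized in the complement of $Z$ and the other edges. Such a destabilization lowers one length by 1, and either preserves or destabilizes $L(\xi)$.

**Lemma 4.** *Let $\alpha$ be a subarc, disjoint from $Z$, of an edge of positive length. Suppose that $\alpha$ and a Legendrian arc $\alpha'$ bound a disc which meets $G\cup Z$ only in $\alpha$. Let their twisting numbers relative to the disc be $-t$ and $-t'$. If $t\ge\max(t',0)+3$, the realization is not reduced.*

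*Proof.* Stabilize $\alpha'$ if necessary until its twisting is nonpositive, and make the disc convex. The dividing set has more endpoints on $\alpha$ than on $\alpha'$. So some outermost arc has both ends on $\alpha$, and it yields a bypass. ∎

The next proposition follows the method of [CGH1, CGH2]. We give a proof because we have to keep track of $K$.

**Proposition 1.** *Every sequence of reduced realizations has a subsequence of the form $\xi_i=\xi_*(F_i)$, where:*

1. *$\xi_*$ is a fixed realization, with a Legendrian foliation on an open set $U\subset S^3\setminus Z$. The set $U$ is a union of tubes about edges, slabs about bands in faces, and prisms in tetrahedra, and $G\cap U$ is a union of leaves.*
2. *$F_i\subset U$ is a closed horizontal normal surface, possibly empty. The number of its sheets in each tube, slab and prism tends to infinity.*
3. *Every integral linear form in the normal coordinates either vanishes on all the $F_i$, or tends to infinity in absolute value.*

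*Proof.* **Step 1: the faces.** Near each edge, make each $\xi_i$ tangent to a product foliation parallel to the edge, for which the faces are vertical. Make the hexagons convex.

The dividing set of a hexagon has a fixed number of endpoints on each short side. It has $2\ell_e+\mathrm{const}$ endpoints on the side in $e$. If $\ell_e>0$, an outermost arc with both ends on $e$ yields a bypass, so it must lie within a bounded number of endpoints of $Z$. Hence only boundedly many arcs meet a short side or have both ends on one edge. The other arcs form three parallel families.

Pass to a subsequence in which the dividing sets differ only in the sizes of these families, and the parities of the sizes are constant. Pass to a further subsequence for which the affine span of the vectors of sizes has least possible dimension. A nonconstant integral linear form then takes each value only finitely often. In particular, each family is either constant or *growing*.

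Fix a term $\xi_0$ far out in the sequence. For much later terms, half the differences in size define a system $a_i$ of normal arcs. In every face containing $e$, this system has $\ell_e(\xi_i)-\ell_e(\xi_0)$ endpoints on $e$, so the arcs match up. The vectors $a_i$ have property (3).

By flexibility we may assume that, for $\xi_0$, each growing family runs through a band ruled by Legendrian arcs parallel to its ends. Extend these rulings and the product foliations to a Legendrian foliation of thin slabs about the bands and thin tubes about the growing edges. There $a_i$ thickens to a horizontal surface. Lutz modification along it adds two dividing arcs for each normal arc. By flexibility again, we may assume that $\xi_i=\xi_0(a_i)$ near the 2–skeleton.

**Step 2: curves on a tetrahedron.** Let $\Theta$ be a tetrahedron with the vertex balls removed. The system $a_i$ forms a normal multicurve on $\partial\Theta$. Its non-triangular components together have weights $q$, $q'$ and $q+q'$ on the three pairs of opposite edges. Along a subsequence, $q$ and $q'$ are linear forms in $a_i$. If $qq'=0$, all these components are quadrilaterals.

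Suppose that $qq'\neq0$. Then $n=\min(q,q')\to\infty$. Let $e$ be an edge of weight $q+q'$, let $f$ be a face containing $e$, and let $v$ be the vertex of $f$ opposite $e$. There are $n$ nested parallel arcs which leave $e$ through $f$, cross the three edges at $v$, and return to $e$ through $f$. They span a vertical strip of height $n+O(1)$.

Take a divide near the outer side of this strip, and push its interior into $\Theta$. Together with the segment $\alpha\subset e$ between its ends, it bounds a disc in $\Theta$. Its twisting is $O(1)$, while that of $\alpha$ is $-2n+O(1)$. This contradicts Lemma 4. So only triangles and quadrilaterals occur.

Let $c$ be one of these, with multiplicity $n\to\infty$. Let $\omega$ be its winding number for $\xi_0$, cooriented into $\Theta$. We claim that $\omega=1$. By (W), $\omega\ne0$.

The vertical annulus over $c$ contains a segment $\alpha$ of an edge, with twisting $-n+O(1)$. A divide crosses this annulus from bottom to top, circling it $n/|\omega|+O(1)$ times. Push the divide into $\Theta$ and join it to the ends of $\alpha$. The resulting arc $\alpha'$ is the image of a parallel copy of $\alpha$ under that many full twists of a ball in $\Theta$. So $\alpha\cup\alpha'$ bounds a disc in $\Theta$.

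Each full twist changes the framing by one. Hence the twisting of $\alpha'$ relative to the disc is $\varepsilon n/\omega+O(1)$, for a universal sign $\varepsilon$. To find the sign, consider the stack on a round disc in the $(x,y)$–plane. There $\omega=1$, and the divide shrinks through Legendrian helices to the central leaf, so $\varepsilon=-1$. Lemma 4 now forces $\omega=1$.

**Step 3: the prisms.** Since $\omega=1$, a neighborhood of the vertical annulus over $c$ is identified with a neighborhood of the vertical boundary of a stack on a disc. Near each end of the annulus, realize a Legendrian circle which bounds, in that stack, a convex disc with one dividing arc. These circles have $\mathrm{tb}=-1$. So they also bound disjoint convex discs in $\Theta$, each with one dividing arc.

By flexibility and (F1), the identification extends over the region between the discs. Thus the foliation extends over a prism, which is a stack on a normal disc of type $c$. Lutz modification along discs in this prism only lengthens the stack. By the gluing statement in (F2), it leaves $\Theta$ tight.

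Carry this out, for all $\Theta$ and $c$, for one term $\xi_*$ far out in the sequence. Let $U$ be the union of the open tubes, slabs and prisms. Subtracting the arc system of $\xi_*$ from the much later $a_i$ gives normal surfaces $F_i$, which we place horizontally in $U$. They satisfy (2) and (3). After an isotopy, $\xi_*(F_i)$ and $\xi_i$ agree near $Z$ and the 2–skeleton. Both are tight on each $\Theta$, so (F1) completes the proof. ∎

Each component of $F_i$ carries a line field, and is therefore a torus. We record two further consequences.

**Lemma 5.** *The rotation numbers of the components of $L(\xi)$ are bounded over all reduced realizations $\xi$. Reduced realizations of bounded length represent only finitely many Legendrian links.*

*Proof.* Rotation about the leaves gives a bundle isomorphism $\xi_*\to\xi_*(F)$. It is the identity outside the collar of $F$, and it fixes the tangent vectors of $K$. So rotation numbers are constant along the subsequence of Proposition 1. If the lengths are bounded, then the $F_i$ are empty, and the subsequence itself is constant. ∎

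### 2.4 Sliding across spheres

We now fix a sequence $\xi_i=\xi_*(F_i)$ as in Proposition 1, with $F_i\ne\emptyset$. We say that it can be *shortened* if, along some subsequence, there are a constant $C$ and realizations $\xi_i'$ such that

$$\ell(\xi_i')<\ell(\xi_i)\qquad\text{and}\qquad L(\xi_i')\text{ is $C$–close to }L(\xi_i).$$

Our aim is to show that it always can. The changes in length will be independent of $i$ and confined to growing edges. So the condition $\ell(\xi_i')\ge0$ will hold automatically for large $i$.

For a horizontal surface $H$, let $w(H)$ be the vector whose $e$–coordinate is the number of points of $H\cap e$.

Along any map $S^2\to U$ the leaves can be coherently oriented. The algebraic intersection numbers with the edges, oriented as leaves, form a vector which we call the *flux* of the map. It is a homotopy invariant, and it changes sign with the orientation of the leaves.

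**Lemma 6.** *If some map $S^2\to U$ has flux $\varphi>0$, the sequence can be shortened.*

*Proof.* By the sphere theorem and prime decomposition, $\pi_2$ of a compact submanifold of $U$ is generated over $\pi_1$ by disjoint embedded spheres. The action of $\pi_1$ changes flux only by a sign. Taking parallel copies, we find a disjoint union $\Sigma\subset U$ of spheres, with the leaves oriented near each, whose total flux is $\varphi$.

**A collar independent of $i$.** Let $E_1,\dots,E_r$ generate the monoid of horizontal normal surfaces in $U$. Put them in general position with respect to one another and to $\Sigma$. Choose a collar $\Sigma\times[-3,3]$ in which they are products, and which misses the points $E_j\cap G$. Put $\Omega=\Sigma\times[-\frac12,\frac12]$.

A closed horizontal surface passes through any given point of $U$. By compactness, finitely many Lutz modifications of $\xi_*$ therefore produce a structure $\zeta$ for which the leaf segments from $\Sigma$ to $\sigma(\Sigma)$ lie in the interior of $\Omega$. Further modifications preserve this property. Let $B$ be the sum of the surfaces used. For large $i$, the difference $F_i-B$ is a nonnegative combination of the $E_j$, and $\xi_i=\zeta(F_i-B)$.

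The curves $(F_i-B)\cap\Sigma$ are cooriented by the leaves. They are therefore level curves of an integer-valued function on the complement of the graph $\Sigma\cap\bigcup E_j$. Each runs at most once over any edge of this graph, so only finitely many types of curve occur.

After passing to a subsequence, $F_i-B$ thus meets the collar in parallel copies of fixed disjoint annuli $c\times[-3,3]$, which miss $G$. Gather each family, along the leaves, into a thin foliated box over its annulus. For $\xi_i$, the box is a region between two graphs in some $M_\omega$, and its height increases by $2\pi$ with each added sheet. It meets $\Omega$ within $\{|y|\le1\}$.

We may assume that the number of sheets in each box is constant or tends to infinity. In the latter case $\omega\neq0$ by (W), because $c$ lies on a sphere. Pass to a subsequence in which the growing heights are large, increasing, and constant modulo the number $s$ of Lemma 3. Call its first term $\xi_1$. Lemma 3 then gives contact embeddings

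$$\iota_i\colon(\Omega,\xi_1)\to(S^3,\xi_i)$$

which are the inclusion outside the boxes, and which map the part of $\Omega$ in each box into that box. In particular $\iota_i^{-1}(G)=G\cap\Omega$.

**The slide.** Consider one component of $\Sigma$. Let $Y$ be the ball that it bounds on the side for which its flux counts the exits of $G$ from $Y$ minus the entrances. Choose a leaf-preserving diffeomorphism $g$, supported in the corresponding component of $\Omega$, which equals $\sigma$ near $\partial Y$. Define

$$\xi_1'=\xi_1\ \text{ on }Y,\qquad \xi_1'=g^*\xi_1\ \text{ on }S^3\setminus Y.$$

This is a smooth contact structure for which $G$ is Legendrian. An edge loses one turn at each exit and gains one at each entrance. On $Y$, the structures $\xi_1$ and $g^*\xi_1$ are tight and agree near the boundary. So $\xi_1'$ is isotopic to $g^*\xi_1$, and it is tight.

Do this for every component of $\Sigma$. The result has length $\ell(\xi_1)-\varphi$. By (F1) for $S^2\times I$, it equals $h^*\xi_1$, where $h$ is isotopic to the identity with support in $\Omega$.

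Put $h_i=\iota_ih\iota_i^{-1}$, extended by the identity, and $\xi_i'=h_i^*\xi_i$. Then $\ell(\xi_i')=\ell(\xi_i)-\varphi$. Applying (F3) to the fixed tangles $K\cap\Omega$ and $h(K\cap\Omega)$ gives the constant $C$. ∎

A sequence of curves in $F_i\setminus G$ is *bounded* if the curves cross the faces a bounded number of times. A sequence of subsurfaces is *bounded* if they meet a bounded number of normal discs. We usually suppress the index $i$.

**Lemma 7.** *Suppose that no flux $\varphi$ satisfies $\varphi>0$. Then discs in $F_i$ with bounded boundary are bounded. This holds also if the boundary is allowed to touch itself.*

*Proof.* Otherwise there are discs $D_i$ of unbounded weight whose boundaries follow the same sequence of normal disc and arc types. Among them we can find two with $w(D_j)>w(D_i)$. Join their boundaries by an annulus in $U\setminus G$. The intersections of a horizontal disc with $G$ all have the same sign. So the resulting sphere has flux $w(D_j)\pm w(D_i)>0$, a contradiction. ∎

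### 2.5 An innermost solid torus

Property (3) of Proposition 1 guarantees that bounded pieces of $F_i$ occur in thick packets.

**Lemma 8.** *Let $H\subset F_i$ be connected and bounded. For each $m$ and all large $i$, the surface $H$ is one of $m$ disjoint consecutive parallel copies of itself in $F_i$.*

*Proof.* Give the normal discs of each type the positions $\frac12,\frac32,\dots$. Let $u$ be the position of one disc which meets $H$. Every disc meeting $H$ then has position $\pm u+\lambda$, where $\lambda$ is an integral linear form in the normal coordinates, with bounded coefficients. The sign is well defined because $F_i$ is two-sided.

Now regard $u$ as a variable. Mark the values at which one of these positions reaches an end of its range, or at which two different discs of one type have the same position. The marks are halves of values of finitely many integral linear forms, and the actual value of $u$ is unmarked. The unmarked interval containing it has positive length. By property (3), this length tends to infinity.

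Half-integers in the interval give parallel copies of $H$. Suppose that two copies at bounded distance overlap, in discs with positions $\pm u+\lambda$ and $\pm u+\lambda'$. If the signs are opposite, there is a mark between the two values of $u$. If they agree, $\lambda-\lambda'$ is nonzero and bounded. Both are impossible for large $i$. ∎

The next proposition produces either a solid torus bounded by a component of $F_i$, or what is called a monogon$\,\times\, S^1$ in the theory of branched surfaces; compare [FO].

**Proposition 2.** *Suppose that no flux $\varphi$ satisfies $\varphi>0$. After passing to a subsequence and isotoping along the leaves, there are a solid torus $W$, a ball $Y\subset\operatorname{int}W$ and a surface $H\subset\partial W$, all independent of $i$, such that:*

1. *$F_i\cap(W\setminus\operatorname{int}Y)=H$.*
2. *Either $H=\partial W$, or $H$ is an annulus whose core is a longitude of $W$ with winding number zero. In the second case the rest of $\partial W$ is a vertical annulus disjoint from $G$.*
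3. *For each $m$ and all large $i$, the structure $\xi_i$ has a stack of height $m$ on $H$, lying outside $W$.*

*Proof.* Winding numbers are taken with respect to $\xi_*$. We regard each family of normally parallel components of $F_i$ as one thick torus.

Between these tori, let $P$ be the union of the leaf segments which join consecutive sheets in the tubes, slabs and prisms. This is the usual parallelity bundle of a normal surface; see [La]. It is an $I$–bundle whose vertical boundary consists of annuli disjoint from $G$. The rest of the complement of $F_i$ has only finitely many forms, up to isotopy along the leaves. So the vertical boundary of $P$ is bounded, and so are the numbers of tori and of components of $P$.

Along a subsequence, each torus and each component of $P$ is either independent of $i$ or has weight tending to infinity. In the latter case we call it *large*. A large torus meets a large component of $P$ on each of its sides.

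Let $Q$ be a large component of $P$, and let $Q'$ be a component of its horizontal boundary. By Lemma 7, $Q'$ does not lie in a disc bounded by one of its boundary curves. So $Q'$ is obtained from a torus, or from an essential annulus, by removing bounded discs. We call these discs *holes*.

Coorient $\partial Q'$ inward. By equation (1), the boundary of a hole has winding number $-1$, and the two essential boundary curves, if present, have opposite winding numbers. The two boundary curves of a vertical annulus of $Q$ have equal winding numbers. We make three observations.

**(a)** *Bounded essential simple curves on a large torus are isotopic.* Otherwise two of them would cut the torus into boundedly many discs with bounded boundary. By Lemma 7 the torus would be bounded.

**(b)** *If $Q'$ is a torus with holes, then $Q$ is a product joining two different tori.* If $Q$ were twisted, we could cap off its zero section with discs parallel to the holes, and obtain a Klein bottle in $S^3$. So $Q$ is a product. Its ends lie on different tori, because a torus cannot contain two disjoint subsurfaces of genus one.

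**(c)** *If both boundary curves of a vertical annulus $A$ of $Q$ are essential on one torus, their winding numbers are zero.* The curves divide the torus into two annuli. Their coorientations point into the same annulus, since otherwise its union with $A$ would be a Klein bottle. By equation (1) the winding numbers are opposite. They are also equal.

**Step 1: bounded essential simple curves on large tori have winding number zero.** Call a large torus *bad* if it carries a counterexample. Let $T$ be bad. Choose a side of $T$, and a large $Q$ on that side with $Q'\subset T$.

If $Q'$ is a torus with holes, push the curve off the holes and slide it across $Q$. By (b), the other end of $Q$ lies on a different bad torus.

If $Q'$ is an annulus with holes, then by (a) one of its boundary curves has positive winding number. The curve at the other end of its vertical annulus has the same winding number. It therefore does not bound a hole, and is essential. By (c), it lies on a different bad torus.

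So each bad torus has another on each of its sides. This is impossible for a finite nonempty family of disjoint separating tori.

It follows that the boundary curves of a vertical annulus of a large $Q$ either both bound holes or are both essential. In the latter case we call the annulus *essential*.

**Step 2: an innermost region.** Every torus in $S^3$ bounds a solid torus. Let $V_0$ be minimal, under inclusion, among the solid tori bounded by components of $F_i$. Let $R\subset V_0$ be the complementary region of $F_i$ adjacent to $T_0=\partial V_0$.

The other boundary tori $T_1,\dots,T_r$ of $R$ bound regions $X_j\subset V_0$ which are not solid tori. So $T_j$ is incompressible in $X_j$, and $V_j=S^3\setminus\operatorname{int}X_j$ is a solid torus.

We claim that $R=V_0\,\#\cdots\#\,V_r$. Otherwise an irreducible summand of $R$ has at least two boundary tori, and its boundary is then incompressible. Glue back those $X_j$, $j\ge1$, which are adjacent to this summand. We obtain $S^3$ or $V_0$, containing an incompressible torus, which is absurd. Thus $\pi_1(R)$ is the free product of the infinite cyclic groups $\pi_1(V_j)$.

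**Step 3: the choice of $W$.** If $R$ contains no large component of $P$, put $W=V_0$ and $H=T_0$.

Suppose that it contains one. No nontrivial element of one free factor of $\pi_1(R)$ is conjugate into another, so case (b) does not occur in $R$. Hence every large component in $R$ has an essential annulus $A$.

By Step 1, Lemma 8 and (W), a boundary curve of $A$ on $T_j$ is not a meridian of $V_j$. So $A$ is $\pi_1$–injective in $R$, both its boundary curves lie on the same $T_j$, and it is incompressible in $V_j$. It is therefore parallel, across a solid torus $W\subset V_j$, to an annulus $H\subset T_j$. For this $j$, choose $A$ and $W$ so that $W$ is minimal.

We claim that no large $Q\subset R$ meets the interior of $H$. Such a $Q$ would lie in $W$. An essential annulus of $Q$ which met $H$ and differed from $A$ would cut off a smaller solid torus. So $A$ would be the only essential annulus of $Q$, and $Q$ would be twisted over a Möbius band with holes. Capping the holes would give a Möbius band in $W$ whose boundary generates $\pi_1(W)$. This is impossible, and the claim follows.

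**Step 4: the ball and the stacks.** In either case, remove the large components of $P$ from $R$. Let $W^\circ$ be the closure of the remaining piece which is adjacent to $H$. It lies in $W$, contains $\partial W$, and may be taken independent of $i$.

Each annulus in the frontier of $W^\circ$ is either $\pi_1$–injective in $R$, or has its core null-homotopic in $W^\circ$, across a hole. So any null-homotopy in $R$ of a loop in $W^\circ$ can be cut off along the frontier. Hence $\pi_1(W^\circ)$ injects into the free group $\pi_1(R)$.

By the loop theorem, $\partial W$ compresses in $W^\circ$. The resulting sphere, pushed into the interior, bounds a ball $Y\subset W$ which contains $W\setminus W^\circ$. This proves assertions 1 and 2.

Finally, $H$ has no adjacent parallel copy on the side of $W$. In the first case this follows from the minimality of $V_0$. In the second it holds because $P$ ends at $A$. So the copies supplied by Lemma 8 all lie outside $W$. Each contributes a full turn to $\xi_i$, which proves assertion 3. ∎

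### 2.6 A uniform stabilization theorem

**Proposition 3.** *Every sequence as in Proposition 1, with $F_i\neq\emptyset$, can be shortened.*

*Proof.* By Lemma 6 we may assume that Proposition 2 applies. Place the Lutz collar of $H$ outside $W$, so that $\xi_i=\xi_*$ on $W\setminus\operatorname{int}Y$. By (F1), the structures $\xi_i|_Y$ are all isotopic relative to $\partial Y$.

We thus have fixed tight solid tori $W_m=W\cup H\times[0,m]$. For each $m$ and all large $i$, there is a contact embedding $\iota_i\colon W_m\to(S^3,\xi_i)$. Outside $Y$, the graph $\iota_i^{-1}(G)$ is independent of $i$, and we denote it by $G$. In the stack it consists of the leaves through $H\cap G$.

We shall find one $m$, and one diffeomorphism $h$ of $W_m$, such that:

- $h$ is isotopic to the identity relative to a neighborhood of the boundary;
- $h$ is contact near $Y$ and near $Z\cap W$;
- $h(G)$ is Legendrian, with smaller length than $G$.

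Then $\xi_i'=(\iota_ih\iota_i^{-1})^*\xi_i$ is a shorter realization, and Lemma 1 supplies the constant $C$.

**Case 1: $H=\partial W$.** Perturb $H$ to be convex. Powers of $\sigma$ identify the boundary germs of all the $W_m$. By the finiteness statement in (F2), there are $0<a<m$ and a contactomorphism $j\colon W_a\to W_m$ equal to $\sigma^{m-a}$ near the boundary.

Let $g\colon W_a\to W_m$ stretch the leaves. We take it to be the identity near $W$, and $\sigma^{m-a}$ near the boundary. Then $h=jg^{-1}$ is the identity near $\partial W_m$. As $W_m$ is a solid torus, $h$ is isotopic to the identity relative to the boundary. It is contact on $W$, and $h(G)=j(G\cap W_a)$ is Legendrian. The length has dropped by $(m-a)\,w(H)>0$.

**Case 2: $H$ is an annulus.** By (W) we can fix $a$ so large that the vertical boundary of $W_a$ contains a closed divide, and the interior of $H\times[a,2a]$ contains a parallel closed divide $\gamma$.

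Shrink $W_a$ slightly and round its corners. We obtain a solid torus $W'$ with convex boundary, which contains $Y$ and $(G\cup Z)\cap W$. We can arrange that $\partial W'$ contains a longitudinal Legendrian curve with twisting zero. Its dividing curves are then parallel to that curve.

Lemma 2 gives a contact embedding $j$ of $W'$ into a small neighborhood of $\gamma$. It respects the core and the framing, so it is smoothly isotopic in $W_{2a}$ to the inclusion. Extend this isotopy to $W_{2a}$, relative to the boundary. The leaf segments which make up $G\setminus W'$ become arcs from $j(W')$ to $H\times\{2a\}$.

Since $H$ is longitudinal, $W_a$ is a collar of an annulus in $\partial W_{2a}$ which these arcs do not meet. So we can push the arcs out of $W_a$, and then approximate them by Legendrian arcs. The graph now lies in $H\times(a,2a]$. The length of an edge $e$ has changed by some constant $c_e$. If $e$ misses $H$ then $c_e=0$, because $j$ is contact.

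Now take $m=2a+k+1$. Translate this part of the graph outward by $\sigma^k$, shortening the leaf segments which lie beyond it. Let $h$ be the composite of all these isotopies. It equals $\sigma^kj$ on $W'$, and it changes $\ell_e$ by

$$c_e-k\,w_e(H).$$

Any positive $k>\max_e c_e$ will do, provided that $w(H)\neq0$. To see that $w(H)\neq0$, recall that $G$ meets $F_i$ only in the tubes, and that the region between two consecutive sheets in a tube lies in $P$. If $H$ missed $G$, it would therefore miss the tubes, and we treat that possibility as follows.

Enlarge $W$ by a vertical finger running through the adjacent component of $P$, along a bounded path from $A$ to a leaf of $G$. This is an isotopy of $A$ within $P$. It preserves all the conclusions of Proposition 2, by Lemma 8, and it makes $w(H)\neq0$. We make this enlargement, if it is needed, before starting Case 2. ∎

**Theorem 1** (Uniform stabilization). *For every link type $\mathcal X$ there are an integer $N$ and a Legendrian representative $L_\infty$ with the following properties.*

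1. *For every Legendrian link $L$ of type $\mathcal X$, the link $S^N(L)$ is a stabilization of $L_\infty$. Hence, if $L$ and $L'$ have the same classical invariants, $S^N(L)$ and $S^N(L')$ are Legendrian isotopic.*
2. *Two transversal links of type $\mathcal X$ with the same classical invariants become transversally isotopic after each component is stabilized $N$ times.*

*Proof.* There is a constant $C$ with the following property. Every reduced realization $\xi$ of total length greater than $C$ admits a realization $\xi'$ such that $\ell(\xi')<\ell(\xi)$ and $L(\xi')$ is $C$–close to $L(\xi)$. For otherwise, counterexamples for $C=1,2,\dots$ would form a sequence contradicting Propositions 1 and 3.

By Lemma 5, the rotation numbers of reduced realizations are bounded in absolute value by some $\rho$. Also, the reduced realizations of total length at most $C$ represent finitely many Legendrian links. By (F3) these have a common stabilization $L_\infty$, obtained from each by at most $C'$ stabilizations.

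Let $p(L)$ be the vector of the numbers $\frac12(1-\mathrm{tb}\pm\mathrm{rot})$, taken over all components and both signs. A stabilization raises one coordinate of $p$ by 1. So $L$ has exactly one stabilization with any prescribed integer vector $p\ge p(L)$.

Given $L$, realize $S^{c_0}(L)$ and destabilize edges to obtain a reduced realization $\xi^0$. As long as the total length exceeds $C$, pass to $\xi'$ and destabilize edges again. This yields reduced realizations $\xi^0,\dots,\xi^k$ of decreasing length, the last of total length at most $C$.

Put $L^j=L(\xi^j)$. Along this sequence no component's $\mathrm{tb}$ decreases, and all rotation numbers lie in $[-\rho,\rho]$. Therefore, in every coordinate,

$$p(L^j)\le p(L^0)+\rho\le p(L)+c_0+\rho .$$

Let $N=c_0+\rho+\max(C,C')$. Any two consecutive links in the list $L,L^0,\dots,L^k,L_\infty$ have a common stabilization with $p\le p(L)+N$. So all of them have the same stabilization with $p=p(L)+N$. That stabilization is $S^N(L)$, which proves (1).

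For (2), recall that a transversal link is the positive push-off of a Legendrian link, with $\beta=\mathrm{tb}-\mathrm{rot}$. Negative Legendrian stabilization preserves the push-off, and positive stabilization stabilizes it [EFM]. Choose Legendrian approximations of the two links. Stabilize them negatively until their classical invariants agree, and apply (1). ∎

**Remark.** The path from $L$ to $L_\infty$ may be arbitrarily long. The bound is uniform because the stabilizations spent on one shortening are recovered, and can be used again for the next. The examples of [ELT] show that $N$ must depend on $\mathcal X$.

## 3 Closed braids and grid diagrams

We now combine Theorem 1 with work of Dynnikov and Prasolov to obtain simplification theorems. We close with some questions.

### 3.1 Simplification after boundedly many stabilizations

We first recall the dictionary in Propositions 2 and 3 of Ng and Thurston [NT]. Call two grid diagrams *exchange equivalent* if they are related by commutations and cyclic permutations. There are four kinds of grid stabilization: NE and SW, of *type I*, and SE and NW, of *type II*. A diagram $R$ determines three objects.

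- A Legendrian link $L_+(R)$. Its isotopy class corresponds to the class of $R$ modulo exchange equivalence and type I moves. The NW and SE stabilizations stabilize it positively and negatively.
- A Legendrian representative $L_-(R)$ of the mirror image, for which the roles of the two types are reversed.
- A closed braid, which is transversally isotopic to the positive push-off of $L_+(R)$. Exchange equivalence and the NE and SE moves change it only by braid isotopy and exchange moves. The SW and NW stabilizations act as positive and negative braid stabilizations. Every closed braid arises from some $R$.

The four kinds of stabilization change the classical invariants of $L_\pm(R)$ in linearly independent ways. So the net number of stabilizations of each kind on each component, in a sequence of moves from $R$ to $R'$, depends only on $R$ and $R'$. Denote this vector by $d(R,R')$.

A sequence of moves also induces an isotopy class of homeomorphisms between the pairs ($S^3$, link). We need two results of Dynnikov and Prasolov [DP2].

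**(DP1)** Suppose that one such class from $R$ to $R'$ is induced both by a sequence without type II moves and by a sequence without type I moves. Then $R$ and $R'$ are exchange equivalent. (This is the uniqueness part of their Theorem 1.3, proved in their Section 4.)

**(DP2)** Let $R'$ be obtained from a given diagram by sufficiently many NE and SW stabilizations on each component. Then every class from $R'$ to itself is induced by a sequence without type I moves. (This is their Proposition 4.1, together with the finite generation of the symmetry group stated in their Section 3.)

**Lemma 9.** *For each link type there is an $N$ with the following property. Let $R$ and $R'$ be diagrams of this type with $d(R,R')=0$.*

1. *If $L_+(R)=L_+(R')$, the diagrams become exchange equivalent after $N$ stabilizations of each of the kinds NE and SW on each component.*
2. *In general, they become exchange equivalent after $N$ stabilizations of each of the four kinds on each component.*

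*Proof.* The conclusion of (DP2) depends only on $L_-(R')$. Apply Theorem 1 to the mirror link type. After increasing $N$ and stabilizing $L_\infty$, we may assume that this conclusion holds for every diagram whose $L_-$ is a stabilization of $L_\infty$.

In (1), the stabilized diagrams have the same $L_+$. By Theorem 1 they also have the same $L_-$, which is a stabilization of $L_\infty$. So they are joined by a sequence without type II moves, and by a sequence without type I moves. By (DP2) we may alter the second so that it induces the same class as the first. Now apply (DP1).

For (2), take $N$ large enough to serve in Theorem 1 for the link type itself as well. The type II stabilizations then make the links $L_+$ agree, and (1) applies. ∎

**Theorem 2** (Markov's theorem with bounded stabilization). *For every link type $\mathcal X$ there is an integer $N$ with the following properties.*

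1. *Let $X_+$ be any closed braid representative of $\mathcal X$, and let $X_-$ be one of minimal braid index. After at most $N$ stabilizations, $X_+$ can be changed to $X_-$ by braid isotopy, exchange moves and destabilizations.*
2. *Let $TX_+$ and $TX_-$ be transversally isotopic closed braids of type $\mathcal X$. Suppose that each component of $TX_+$ has at least as many strands as the corresponding component of $TX_-$. After at most $N$ positive stabilizations, $TX_+$ can be changed to $TX_-$ by braid isotopy, exchange moves and positive destabilizations.*

*Proof.* Choose diagrams $R_+$ and $R_-$ for the two braids.

(1) The Bennequin invariants of a closed braid and of its mirror image are bounded above in each knot type, and their sum is $-2$ times the braid index. So for the components of $X_-$ both are bounded below. It follows that the NW and SW coordinates of $d(R_+,R_-)$ are bounded above in terms of $\mathcal X$.

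Make these coordinates nonpositive by boundedly many stabilizations of $R_+$, and then make them zero by stabilizing $R_-$. Make the other coordinates zero by NE and SE stabilizations, which do not affect the braids. Now apply Lemma 9(2), and finally undo all the stabilizations of $R_-$.

(2) Legendrian links with transversally isotopic push-offs have a common negative stabilization [EFM]. So after SE stabilizations we have $L_+(R_+)=L_+(R_-)$. The SE and NW coordinates of $d$ then vanish.

By the hypothesis on strands, we can make the SW coordinates vanish by stabilizing $R_-$ alone. Make the NE coordinates vanish by NE stabilizations. Apply Lemma 9(1), and undo the stabilizations of $R_-$. No NW move has been used, so every braid stabilization and destabilization is positive. ∎

**Remark.** An exchange move can be replaced by one positive stabilization and one positive destabilization [BW]. So the Markov tower in (1), and the transversal Markov tower of [OS, Wr] in (2), need never rise more than $N+1$ above the initial braid index.

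**Theorem 3** (Monotonic simplification after bounded stabilization). *For every link type $\mathcal X$ there is an integer $N$ with the following property. Let $R$ be any grid diagram of $\mathcal X$, and let $R_0$ be one of minimal size. After at most $N$ stabilizations, $R$ can be changed to $R_0$ by commutations, cyclic permutations and destabilizations.*

*Proof.* The numbers $\mathrm{tb}\pm\mathrm{rot}$ are Bennequin invariants of push-offs, so they are bounded above for the components of $L_+(R)$ and $L_-(R)$. There are only finitely many minimal diagrams. Hence all coordinates of $d(R,R_0)$ are bounded above in terms of $\mathcal X$.

Make them nonpositive by boundedly many stabilizations of $R$, and then make them zero by stabilizing $R_0$. Apply Lemma 9(2), and undo the stabilizations of $R_0$. ∎

### 3.2 Some open problems

1. Find an explicit bound for the least $N$ in Theorem 1. Is it bounded by a function of the braid index of $\mathcal X$ alone?

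2. The torsion order of knot Floer homology is less than the bridge number [JMZ]. This limits the number of stabilizations through which the transversal invariants in that theory can distinguish two knots. Does the bridge number also control $N$?

3. Does Theorem 1 hold in other tight contact 3–manifolds? The topology of $S^3$ enters mainly in Proposition 2, where we use the absence of Klein bottles and the fact that every torus bounds a solid torus.

## References

[Be] D Bennequin, *Entrelacements et équations de Pfaff*, Astérisque 107–108 (1983).

[BM1] J S Birman, W W Menasco, *Studying links via closed braids V: the unlink*, Trans. Amer. Math. Soc. 329 (1992).

[BM2] J S Birman, W W Menasco, *Stabilization in the braid groups I: MTWS*, Geom. Topol. 10 (2006).

[BM3] J S Birman, W W Menasco, *Stabilization in the braid groups II: transversal simplicity of knots*, Geom. Topol. 10 (2006).

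[BW] J S Birman, N C Wrinkle, *On transversally simple knots*, J. Differential Geom. 55 (2000).

[Co] V Colin, *Chirurgies d'indice un et isotopies de sphères dans les variétés de contact tendues*, C. R. Acad. Sci. Paris 324 (1997).

[CGH1] V Colin, E Giroux, K Honda, *On the coarse classification of tight contact structures*, arXiv:math/0305186.

[CGH2] V Colin, E Giroux, K Honda, *Finitude homotopique et isotopique des structures de contact tendues*, Publ. Math. IHÉS 109 (2009).

[DG] F Ding, H Geiges, *Handle moves in contact surgery diagrams*, J. Topol. 2 (2009).

[Dy] I Dynnikov, *Arc-presentations of links: monotonic simplification*, Fund. Math. 190 (2006).

[DP1] I Dynnikov, M Prasolov, *Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions*, Trans. Moscow Math. Soc. (2013).

[DP2] I Dynnikov, M Prasolov, *An algorithm for comparing Legendrian knots*, Int. Math. Res. Not. (2026); numbering as in arXiv:2309.05087.

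[El1] Y Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier 42 (1992).

[El2] Y Eliashberg, *Classification of contact structures on $\mathbb R^3$*, Int. Math. Res. Not. (1993).

[EFM] J Epstein, D Fuchs, M Meyer, *Chekanov–Eliashberg invariants and transverse approximations of Legendrian knots*, Pacific J. Math. 201 (2001).

[Et] J B Etnyre, *Neighborhoods of transverse knots and destabilizations*, arXiv:2512.15651.

[EH] J B Etnyre, K Honda, *Knots and contact geometry I*, J. Symplectic Geom. 1 (2001).

[ELT] J B Etnyre, D J LaFountain, B Tosun, *Legendrian and transverse cables of positive torus knots*, Geom. Topol. 16 (2012).

[ENV] J B Etnyre, L Ng, V Vértesi, *Legendrian and transverse twist knots*, J. Eur. Math. Soc. 15 (2013).

[FO] W Floyd, U Oertel, *Incompressible surfaces via branched surfaces*, Topology 23 (1984).

[FT] D Fuchs, S Tabachnikov, *Invariants of Legendrian and transverse knots in the standard contact space*, Topology 36 (1997).

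[Ge] H Geiges, *An introduction to contact topology*, Cambridge University Press (2008).

[Gi] E Giroux, *Convexité en topologie de contact*, Comment. Math. Helv. 66 (1991).

[Ho1] K Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

[Ho2] K Honda, *Gluing tight contact structures*, Duke Math. J. 115 (2002).

[HK] C-S Hsueh, M Kegel, *Monotone simplification of grid diagrams*, arXiv:2612.09626.

[JMZ] A Juhász, M Miller, I Zemke, *Knot cobordisms, bridge index, and torsion in Floer homology*, J. Topol. 13 (2020).

[La] M Lackenby, *The crossing number of composite knots*, J. Topol. 2 (2009).

[NT] L Ng, D Thurston, *Grid diagrams, braids, and contact geometry*, Proceedings of the Gökova Geometry–Topology Conference 2008; arXiv:0812.3665.

[OS] S Orevkov, V Shevchishin, *Markov theorem for transversal links*, J. Knot Theory Ramifications 12 (2003).

[Wr] N C Wrinkle, *The Markov theorem for transverse knots*, PhD thesis, Columbia University (2002).
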